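# Sets of finite fractional variation have finite fractional perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<\alpha<1$ and bounded $f$ on $\mathbb R^n$ we prove
$$[f]_{W^{\alpha/3,3}}^3\le C\|f\|_\infty^2\,|D^\alpha f|(\mathbb R^n),$$
where $D^\alpha$ is the distributional Riesz fractional gradient. The exponent $3$ is optimal. It follows that the distributional fractional perimeter of Comi and Stefani is comparable to the usual fractional perimeter, and that its measure never has a singular part. We also prove a fractional De Giorgi theorem: at every point of the fractional reduced boundary the blow-up is unique, and it is a half-space unless it is trivial. Finally, only affine maps act by composition on bounded functions of finite fractional variation. In particular, the $L^1$ chain rule asked for by Shieh and Spector fails in every dimension.

## 1. Introduction

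Fix $n\ge1$ and $0<\alpha<1$. The Riesz fractional gradient is
$$\nabla^\alpha f(x)=\mu\int_{\mathbb R^n}\frac{(f(y)-f(x))(y-x)}{|y-x|^{n+1+\alpha}}\,dy,\tag{1.1}$$
where $\mu=\mu_{n,\alpha}>0$ is chosen so that the symbol is $i\xi|\xi|^{\alpha-1}$. The operator $\operatorname{div}^\alpha$ is defined in the same way. For $f\in L^\infty(\mathbb R^n)$, let $D^\alpha f$ be the distribution $\varphi\mapsto-\int f\operatorname{div}^\alpha\varphi$. For open $\Omega$ put
$$|D^\alpha f|(\Omega)=\sup\Big\{\int f\operatorname{div}^\alpha\varphi:\ \varphi\in C_c^\infty(\Omega;\mathbb R^n),\ |\varphi|\le1\Big\}.$$

Comi and Stefani [3] used this *fractional variation* to build a counterpart of De Giorgi's theory of perimeter. Suppose that $D^\alpha\chi_E$ is a Radon measure on $\mathbb R^n$. The *fractional reduced boundary* $\mathscr F^\alpha E$ consists of the points $x$ in its support at which
$$\nu_E^\alpha(x)=\lim_{r\to0}\frac{D^\alpha\chi_E(B_r(x))}{|D^\alpha\chi_E|(B_r(x))}$$
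exists and has length one.

The older fractional perimeter, on which the theory of nonlocal minimal surfaces [1] rests, is
$$P_\alpha(E;\Omega)=\iint_{\mathbb R^{2n}\setminus(\Omega^c\times\Omega^c)}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+\alpha}}\,dx\,dy,\qquad P_\alpha(E)=P_\alpha(E;\mathbb R^n).$$
If $P_\alpha(E;\Omega)<\infty$, then by [3, Prop. 4.8]
$$D^\alpha\chi_E=\nabla^\alpha\chi_E\,dx\ \text{ in }\Omega,\qquad |D^\alpha\chi_E|(\Omega)\le\mu P_\alpha(E;\Omega).\tag{1.2}$$

### The problems and what was known

**Problem 1.** *Is there a set of finite fractional variation and infinite fractional perimeter?* This is asked in [6, §1.1]. For integrable functions, $W^{\alpha,1}\subsetneq BV^\alpha\subset W^{\beta,1}$ for all $\beta<\alpha$ [3]. For sets it was known that $|D^\alpha\chi_E|\ll\mathcal H^{n-\alpha}$ [3], and that a possible singular part is supported on the boundary of $E$ [6].

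**Problem 2.** *Characterize the blow-ups on $\mathscr F^\alpha E$, decide whether they are unique, and prove a structure theorem.* These questions are listed in [3, §1.4]. Tangent sets exist [3]. After a rotation they have the form $\mathbb R^{n-1}\times S$ with $D^\alpha\chi_S\ge0$, and a nontrivial $S$ of finite classical perimeter is a half-line [6]. Stefani [14] obtains half-spaces for nontrivial tangent sets of locally finite classical perimeter. (We quote this last statement from memory and do not use it.)

**Problem 3.** *Does $\|\nabla^\alpha|f|\|_{L^1}\le C\|\nabla^\alpha f\|_{L^1}$ hold? Are bounded functions of finite fractional variation closed under products?* The first question is [13, Open Problem 1.4]. It was answered negatively for $n=1$ in [5], by an unbounded function, and left open there for $n\ge2$. The second is left open in [4] and [6, §1.2], even when the fractional gradients are in $L^1$.

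### Results

We settle all three problems. For $p\ge1$ write
$$\mathcal E_p(f)=[f]^p_{W^{\alpha/p,p}}=\iint\frac{|f(x)-f(y)|^p}{|x-y|^{n+\alpha}}\,dx\,dy .$$
Note that $\mathcal E_p(\chi_E)=P_\alpha(E)$ for every $p$. Constants $c,C$ depend only on $n$ and $\alpha$ unless we say otherwise.

**Theorem A.** *For every $f\in L^\infty(\mathbb R^n)$,*
$$\mathcal E_3(f)\le C\,\|f\|_\infty^2\,|D^\alpha f|(\mathbb R^n).$$

**Theorem B.** *Let $E\subset\mathbb R^n$ be measurable.*

1. $c\,P_\alpha(E)\le|D^\alpha\chi_E|(\mathbb R^n)\le\mu P_\alpha(E)$.
2. *If $\Omega$ is a bounded Lipschitz domain, then $P_\alpha(E;\Omega)\le C|D^\alpha\chi_E|(\Omega)+C_\Omega$.*
3. *If $D^\alpha\chi_E$ is a Radon measure in an open set, then it is absolutely continuous there, with density given by (1.1).*

**Theorem C.** *Let $D^\alpha\chi_E$ be a Radon measure on $\mathbb R^n$. At every $x\in\mathscr F^\alpha E$ the sets $(E-x)/r$ converge in $L^1_{\rm loc}$ as $r\to0$. The limit is $\emptyset$, $\mathbb R^n$, or the half-space $\{y:y\cdot\nu^\alpha_E(x)>0\}$. The points of the third kind are covered by countably many $(n-1)$-dimensional Lipschitz graphs and form a $|D^\alpha\chi_E|$-null set.*

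**Theorem D.** *Let $X=\{f\in C_c(\mathbb R^n):D^\alpha f\in L^1\}$.*

1. *There is $f\in X$ with $\mathcal E_p(f)=\infty$ for all $1\le p<3$.*
2. *If $\Phi:\mathbb R\to\mathbb R$ is continuous and not affine, there is $f\in X$ with $|D^\alpha\Phi(f)|((0,1)^n)=\infty$.*

The choices $\Phi(s)=|s|$ and $\Phi(s)=s^2$ answer both parts of Problem 3 negatively in every dimension. Sets behave better than functions. By Theorem B, the submodularity of $P_\alpha$, and Fubini's theorem,
$$|D^\alpha\chi_{E\cap F}|(\mathbb R^n)+|D^\alpha\chi_{E\cup F}|(\mathbb R^n)\le C\big(|D^\alpha\chi_E|(\mathbb R^n)+|D^\alpha\chi_F|(\mathbb R^n)\big),$$
$$c\,[f]_{W^{\alpha,1}}\le\int_{\mathbb R}|D^\alpha\chi_{\{f>s\}}|(\mathbb R^n)\,ds\le\mu\,[f]_{W^{\alpha,1}}.$$

We do not find sharp constants. In particular, we do not decide whether balls minimize the fractional variation at fixed volume (see [15]).

### Method and credit

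Our method is related to the principle behind Douanla's two-scale calculus [8]: on small scales a Riesz gradient is a classical gradient, and it obeys no other constraint. The principle has two halves.

- The *bridge* identifies microscopic fractional gradients with classical gradients. On $\mathbb R^n$ it is the older identity $\nabla^\alpha=\nabla I_{1-\alpha}$, where $I_{1-\alpha}$ is the Riesz potential [3, 9, 13].
- *Realization* inserts a prescribed periodic gradient locally, at amplitude $\varepsilon^\alpha$ and with error $O(\varepsilon^\alpha)$.

In [8] these are used in $L^2$, for homogenization. We carry realization to $L^1$.

For Theorems A–C we apply the identity $\nabla^\alpha=\nabla I_{1-\alpha}$ at all scales at once. This gives a curl-free field $V$ on the upper half-space, conjugate in the sense of [12, 16] to a Caffarelli–Silvestre extension $U$ of $f$ [2]. The total variation controls the turning of $V/|V|$. Because $V$ is curl-free, $\nabla U$ and $\nabla|V|$ are orthogonal up to this turning. The exponent $3$ was suggested by the Wolff-energy estimates of Mateu, Prat and Verdera [10] for *positive* measures.

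For Theorem D we iterate realization with cell profiles that concentrate. The resulting random-walk behaviour is like that of Riesz transforms on Cantor sets [11].

## 2. Localization and compactness

The first lemma is a form of the Leibniz rule of [3]. For $f=\varepsilon^\alpha u(x/\varepsilon)$ it is the $L^1$ version of the realization estimate of [8].

**Lemma 2.1.** *If $f\in L^\infty$ and $\eta\in C_c^\infty$, then $D^\alpha(\eta f)=\eta D^\alpha f+T_\eta f$, where*
$$\|T_\eta f\|_1\le\int|f|\,k_\eta,\qquad k_\eta(y)=\mu\int\frac{|\eta(x)-\eta(y)|}{|x-y|^{n+\alpha}}\,dx,\qquad\|k_\eta\|_1\le C\|\eta\|_{W^{1,1}}.$$

*Proof.* For a test field $\varphi$,
$$\operatorname{div}^\alpha(\eta\varphi)(y)-\eta(y)\operatorname{div}^\alpha\varphi(y)=\mu\int\frac{(\eta(x)-\eta(y))\,\varphi(x)\cdot(x-y)}{|x-y|^{n+1+\alpha}}\,dx .$$
Multiply by $f(y)$, integrate, and use Fubini's theorem. The last bound follows from $\|\eta(\cdot+h)-\eta\|_1\le2\min(1,|h|)\|\eta\|_{W^{1,1}}$. ∎

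The next lemma collects facts from [3, 6] in the form we need. Write $\Delta_hf=f(\cdot+h)-f$ and $x=(x',x_n)$.

**Lemma 2.2.** *Let $f\in L^\infty(\mathbb R^n)$.*

1. $\|\Delta_hf\|_1\le C|h|^\alpha|D^\alpha f|(\mathbb R^n)$.
2. *If $f_k$ is bounded in $L^\infty$ and $\limsup_k|D^\alpha f_k|(B_R)<\infty$ for every $R$, then a subsequence converges in $L^1_{\rm loc}$.*
3. *If $D^\alpha_if=0$ for all $i<n$, then $f$ depends only on $x_n$.*
4. *If $f(x)=g(x_n)$, then $\langle D^\alpha f,\varphi\rangle=\langle D^\alpha g,\int\varphi_n(x',\cdot)\,dx'\rangle$.*

*Proof.* Take a Schwartz function $\phi$ with $\int\phi=1$ whose Fourier transform is compactly supported and constant near $0$. Put $\phi_j=2^{jn}\phi(2^j\cdot)$ and $\psi_j=\phi_j-\phi_{j-1}$. Then $\phi_j*f\to f$ a.e. as $j\to\infty$, and $\Delta_h(\phi_j*f)\to0$ uniformly as $j\to-\infty$. Hence
$$\Delta_hf=\sum_{j\in\mathbb Z}\Delta_h(\psi_j*f)\quad\text{a.e.}$$
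Since $\|\operatorname{div}^\alpha\varphi\|_1\le C\|\varphi\|_{W^{1,1}}$, we may test $D^\alpha f$ with Schwartz fields.

As $\widehat\psi_0$ vanishes near $0$, we have $\psi_0=\operatorname{div}^\alpha\Psi$ for a Schwartz field $\Psi$. So $\psi_j*f=2^{-j\alpha}\Psi_j*D^\alpha f$ with $\Psi_j=2^{jn}\Psi(2^j\cdot)$, and
$$\|\Delta_h(\psi_j*f)\|_1\le C2^{-j\alpha}\min(1,2^j|h|)\,|D^\alpha f|(\mathbb R^n).$$
Summing gives (1). Statement (2) follows from (1), Lemma 2.1 and the Kolmogorov–Riesz theorem.

For (3), the function $\zeta_j=(-\Delta)^{(1-\alpha)/2}\psi_j$ is Schwartz, and $\partial_i(\psi_j*f)=\zeta_j*D_i^\alpha f=0$. So $\Delta_hf=0$ whenever $h_n=0$. For (4), restrict the symbol of $\operatorname{div}^\alpha$ to the line $\xi'=0$. ∎

## 3. The conjugate extensions

Let $\mathbb H=\mathbb R^n\times(0,\infty)$, with points $(x,t)$, and let $\rho=(|x|^2+t^2)^{1/2}$. On $\mathbb H$, the symbols $\nabla$ and $\operatorname{div}$ refer to all $n+1$ variables. Put
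$$\mathcal L=\Delta_x+\partial_t^2+\frac\alpha t\partial_t,\qquad\gamma^{-1}=\int_{\mathbb R^n}(1+|z|^2)^{-\frac{n+1+\alpha}2}dz.$$
For $f\in L^\infty(\mathbb R^n)$ define
$$U(x,t)=\gamma\int\frac{t^{1+\alpha}f(y)\,dy}{(|x-y|^2+t^2)^{\frac{n+1+\alpha}2}},\qquad V(x,t)=\gamma\int\frac{(y-x)f(y)\,dy}{(|x-y|^2+t^2)^{\frac{n+1+\alpha}2}}.$$
These functions are smooth in $\mathbb H$, with $|U|\le\|f\|_\infty$ and $|V|\le Ct^{-\alpha}\|f\|_\infty$. At every Lebesgue point $x$ of $f$ we have $U(x,t)\to f(x)$ as $t\to0$.

The two convolution kernels are $-t^\alpha\partial_t\Gamma$ and $\nabla_x\Gamma$, where $\Gamma=\frac{\gamma}{n-1+\alpha}\rho^{1-n-\alpha}$. Since $\mathcal L\Gamma=0$,
$$\nabla_xU=-t^\alpha\partial_tV,\qquad\partial_tU=t^\alpha\operatorname{div}_xV,\qquad\partial_iV_j=\partial_jV_i,\qquad\mathcal LV=0.\tag{3.1}$$
In particular $|\nabla U|\le\sqrt n\,t^\alpha|\nabla V|$.

The kernel of $V$ is odd, so $f(y)$ may be replaced there by $f(y)-f(x)$. If $f$ is bounded and Lipschitz, dominated convergence then shows that $V$ is bounded and continuous up to $t=0$, with
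$$V(\cdot,0)=\frac\gamma\mu\nabla^\alpha f.\tag{3.2}$$

If $f\in C_c^\infty$, then moreover
$$|V|\le\frac{C_f}{(1+\rho)^{n+\alpha}},\qquad|\nabla V|\le\frac{C_f(1+t^{-\alpha})}{(1+\rho)^{n+1+\alpha}},\qquad|\nabla U|\le\frac{C_f}{(1+\rho)^{n+1}}.\tag{3.3}$$
For large $\rho$ this follows from the homogeneity of the kernels. For bounded $\rho$, note that $\nabla_xU$ and $\nabla_xV$ are bounded, being the extensions of $\nabla f$, and use (3.1).

## 4. Proofs of Theorems A and B

### Proof of Theorem A

In Steps 1–4, $f\in C_c^\infty$ and $\|f\|_\infty\le1$, so $|U|\le1$.

Put $W=|V|$. It is locally Lipschitz in $\mathbb H$, and $\nabla W=0$ a.e. on $\{V=0\}$. On $\{V\ne0\}$ put $\nu=V/W$ and $q=|\nabla_x\nu|$, with the Hilbert–Schmidt norm. Put $q=0$ elsewhere. Define
$$M=\int_{\mathbb R^n}W(x,0)\,dx,\qquad A=\int_{\mathbb H}t^{2\alpha-1}W^3,\qquad B=\int_{\mathbb H}t^{2-\alpha}|\nabla U|^3,\qquad Q=\int_{\mathbb H}tWq^2 .$$
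By (3.2), $M=\frac\gamma\mu\|\nabla^\alpha f\|_1$. By (3.3), $A<\infty$. We shall prove $\mathcal E_3(f)\le CA$ and $A\le CM$.

**Step 1. Linear estimates.** We claim that
$$\mathcal E_3(f)\le CB,\qquad B\le CA,\qquad\int_{\mathbb H}tW|\nabla U|^2\le CA.\tag{4.1}$$

Let $G(t)=\|\nabla U(\cdot,t)\|_{L^3}$. Join $(x,0)$ to $(x+h,0)$ by two vertical segments and a horizontal segment at height $|h|$. This gives
$$\|\Delta_hf\|_3\le2\int_0^{|h|}G(t)\,dt+|h|G(|h|).$$
The first estimate now follows from Hardy's inequality
$$\int_0^\infty s^{-1-\alpha}\Big(\int_0^sG\Big)^3ds\le(3/\alpha)^3\int_0^\infty s^{2-\alpha}G(s)^3\,ds.$$

The equation $\mathcal LV=0$ is invariant under dilations and horizontal translations. So the interior gradient estimate gives
$$t^3|\nabla V(x,t)|^3\le Ct^{-n-1}\int_{B_{t/2}(x,t)}W^3 .$$
Multiply by $t^{2\alpha-1}$ and integrate. By Fubini's theorem, $B\le C\int t^{2+2\alpha}|\nabla V|^3\le CA$.

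Finally, Hölder's inequality bounds the last integral in (4.1) by $A^{1/3}B^{2/3}$.

**Step 2. Two pointwise estimates.** Almost everywhere in $\mathbb H$,
$$\big|t^\alpha\operatorname{div}_x(WV)-2W\partial_tU\big|\le\sqrt n\,t^\alpha W^2q,\tag{4.2}$$
$$|\nabla U\cdot\nabla W|\le2\sqrt n\,Wq\,|\nabla U|.\tag{4.3}$$

The left sides vanish a.e. on $\{V=0\}$, so we work on $\{V\ne0\}$. There
$$\operatorname{div}_xV=\nu\cdot\nabla_xW+W\operatorname{div}_x\nu.\tag{4.4}$$
Hence $\operatorname{div}_x(WV)=2W\operatorname{div}_xV-W^2\operatorname{div}_x\nu$. Together with (3.1), this gives (4.2).

For (4.3) we use that $V$ is curl-free:
$$\nabla_xW=(\nu\cdot\nabla_x)V=\nu\,(\nu\cdot\nabla_xW)+W(\nu\cdot\nabla_x)\nu .$$
By (3.1),
$$\partial_tU\,\partial_tW=t^\alpha(\operatorname{div}_xV)\,\nu\cdot\partial_tV=-(\operatorname{div}_xV)\,\nu\cdot\nabla_xU .$$
Combining these two identities with (4.4), we obtain
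$$\nabla U\cdot\nabla W=\nabla_xU\cdot\big(\nabla_xW-\nu\operatorname{div}_xV\big)=W\,\nabla_xU\cdot\big((\nu\cdot\nabla_x)\nu-\nu\operatorname{div}_x\nu\big).$$
This proves (4.3).

**Step 3. The variation controls the turning.** For $\psi=1$ and for $\psi=U^2$ we claim that
$$\int_{\mathbb H}t\psi Wq^2\le-\int_{\mathbb H}t\,\nabla\psi\cdot\nabla W-(1-\alpha)\int_{\mathbb H}\psi\,\partial_tW.\tag{4.5}$$

This is an integrated Kato inequality. Let $W_\varepsilon=(W^2+\varepsilon^2)^{1/2}$. We have $\mathcal LV=0$, and $|\nabla V|^2=|\nabla W|^2+W^2|\nabla\nu|^2$ on $\{V\neq0\}$. Therefore, almost everywhere,
$$\mathcal LW_\varepsilon=\frac{|\nabla V|^2}{W_\varepsilon}-\frac{W^2|\nabla W|^2}{W_\varepsilon^3}\ge\frac{W^2q^2}{W_\varepsilon}.$$
Also
$$t\,\mathcal LW_\varepsilon=\operatorname{div}(t\nabla W_\varepsilon)-(1-\alpha)\partial_tW_\varepsilon .$$
Multiply this identity by $\psi$ and integrate by parts over $\{t>\delta,\ \rho<R\}$. Since $|\nabla W_\varepsilon|\le|\nabla V|$, the boundary terms are $O(\delta^{1-\alpha})+O(R^{-\alpha})$ by (3.3). By (3.3) again, $|\nabla V|\in L^1(\mathbb H)$ and $t|\nabla\psi|$ is bounded. Let $\delta\to0$ and $R\to\infty$, and then $\varepsilon\to0$. Monotone convergence on the left and dominated convergence on the right give (4.5).

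Since $\int_{\mathbb H}\partial_tW=-M$, the choice $\psi=1$ yields
$$Q\le(1-\alpha)M.\tag{4.6}$$
For $\psi=U^2$ we drop the nonnegative left side of (4.5). By (4.3), Cauchy–Schwarz, (4.1) and (4.6),
$$(1-\alpha)\int_{\mathbb H}U^2\partial_tW\le4\sqrt n\int_{\mathbb H}tWq|\nabla U|\le C\sqrt{QA}\le C\sqrt{MA}.\tag{4.7}$$

**Step 4. Closing the estimate.** Integrate by parts in $t$, use (3.1), and integrate by parts in $x$. By (3.3), all integrals converge absolutely and there are no boundary terms:
$$\frac{2\alpha}3A=-\int_{\mathbb H}t^{2\alpha}WV\cdot\partial_tV=\int_{\mathbb H}t^\alpha WV\cdot\nabla_xU=-\int_{\mathbb H}t^\alpha U\operatorname{div}_x(WV).$$
Apply (4.2) and integrate by parts in $t$ once more:
$$\begin{aligned}\frac{2\alpha}3A&\le-\int_{\mathbb H}W\,\partial_t(U^2)+\sqrt n\int_{\mathbb H}t^\alpha W^2q\\&=\int_{\mathbb R^n}f^2\,W(\cdot,0)+\int_{\mathbb H}U^2\partial_tW+\sqrt n\int_{\mathbb H}t^\alpha W^2q .\end{aligned}$$
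The first term is at most $M$. The second is bounded by (4.7). The third is at most $\sqrt{nQA}$ by Cauchy–Schwarz. Thus $A\le C(M+\sqrt{MA})$. Since $A<\infty$, we get $A\le CM$. With (4.1) and homogeneity, this proves the theorem for all $f\in C_c^\infty$.

**Step 5. General $f$.** Let $\|f\|_\infty\le1$ and $m=|D^\alpha f|(\mathbb R^n)<\infty$. Write $f_R$ for the mean of $f$ on $B_R$. By Lemma 2.2(1),
$$\int_{B_R}|f-f_R|\le CR^\alpha m,\qquad\text{hence}\qquad|f_{2R}-f_R|\le CR^{\alpha-n}m.$$
Since $\alpha<n$, the means $f_{2^k}$ converge to some $a\in[-1,1]$, and $\int_{B_R}|f-a|\le CR^\alpha m$ for all dyadic $R$.

Take $\eta\in C_c^\infty(\mathbb R^n;[0,1])$ equal to $1$ near $0$, and put $\eta_R=\eta(\cdot/R)$. Then $k_{\eta_R}(y)\le CR^{-\alpha}(1+|y|/R)^{-n-\alpha}$. Constants have zero fractional gradient, so Lemma 2.1 gives
$$|D^\alpha(\eta_R(f-a))|(\mathbb R^n)\le m+C\sum_{k\ge0}R^{-\alpha}2^{-k(n+\alpha)}(2^kR)^\alpha m\le Cm .$$
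Mollification increases neither the supremum norm nor the fractional variation. Apply the smooth case to mollifications of $\eta_R(f-a)$. Fatou's lemma gives $\mathcal E_3(f)=\mathcal E_3(f-a)\le Cm$. ∎

### Proof of Theorem B

Part (1) is Theorem A for $f=\chi_E$, together with (1.2).

For (2), choose $\eta_k\in C_c^\infty(\Omega;[0,1])$, bounded in $W^{1,1}$, with $\eta_k\to\chi_\Omega$ pointwise. Lemma 2.1, Theorem A and Fatou's lemma give
$$P_\alpha(E\cap\Omega)\le\liminf_k\mathcal E_3(\eta_k\chi_E)\le C|D^\alpha\chi_E|(\Omega)+C_\Omega .$$
It remains to note that $P_\alpha(E;\Omega)\le P_\alpha(E\cap\Omega)+P_\alpha(\Omega)$ and $P_\alpha(\Omega)<\infty$.

For (3), apply (2) and (1.2) on balls compactly contained in the open set. ∎

**Remark.** Part (2) needs some hypothesis on $\Omega$. Let $E=\{\sin x>0\}\subset\mathbb R$. Then $\nabla^\alpha\chi_E$ is smooth near the points $\frac\pi2+2\pi k$ and vanishes at them. Let $\Omega$ be the union, over $k\ge1$, of the intervals of length $1/k$ centred at these points. Then $|D^\alpha\chi_E|(\Omega)\le C\sum k^{-2}<\infty$, while $P_\alpha(E;\Omega)\ge c\sum k^{-1}=\infty$.

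## 5. Blow-ups

The main point is a Liouville theorem that assumes no regularity of the set.

**Proposition 5.1.** *If $S\subset\mathbb R$ is measurable and $D^\alpha\chi_S\ge0$, then $S=(c,\infty)$ up to a null set, for some $c\in[-\infty,\infty]$.*

*Proof.* Let $\mathcal S$ be the class of all such sets. It is invariant under translations and positive dilations, and it is closed in $L^1_{\rm loc}$. If $\eta\in C_c^\infty$ and $\eta\ge\chi_{(-R,R)}$, then $|D^\alpha\chi_S|((-R,R))\le\|\nabla^\alpha\eta\|_1$ for every $S\in\mathcal S$. So $\mathcal S$ is compact, by Lemma 2.2(2). Let $U,V$ be the extensions of $\chi_S$ from Section 3.

**Step 1: $V\ge0$.** Let $\widetilde V$ be the corresponding extension of a mollification of $\chi_S$. By (3.2) it is bounded, continuous up to $t=0$, and nonnegative there. Also $|\widetilde V|\le Ct^{-\alpha}$.

The function $b=x^2+T^2-t^2/(1+\alpha)$ satisfies $\mathcal Lb=0$, and $b\ge x^2$ for $0\le t\le T$. The maximum principle on long rectangles gives
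$$\widetilde V+CT^{-\alpha}+\varepsilon b\ge0\qquad\text{for }0<t<T.$$
Let $\varepsilon\to0$, then $T\to\infty$, and then remove the mollification.

**Step 2: for each $\lambda\in(0,1)$ there is $c_\lambda>0$ such that**
$$V\ge c_\lambda t^{-\alpha}\quad\text{on }\{U=\lambda\}.\tag{5.1}$$
Replacing $S$ by $(S-x)/t$, it suffices to bound $V(0,1)$ from below among all $S\in\mathcal S$ with $U(0,1)=\lambda$. The kernels of $U$ and $V$ are integrable and $\mathcal S$ is compact, so the infimum is attained.

Suppose it is zero. Step 1 and the strong maximum principle give $V\equiv0$ for the minimizer. Then $U\equiv\lambda$ by (3.1). This is impossible, because $U(\cdot,t)\to\chi_S$ a.e.

**Step 3: there is no downward transition.** Suppose that $S$ has density $1$ at $a_1$ and density $0$ at $a_2$, with $a_1<a_2$. Choose $T$ so that $U(a_1,t)>3/4$ and $U(a_2,t)<1/4$ for $0<t\le T$. By Sard's theorem, choose $\lambda\in(1/4,3/4)$ that is a regular value of both $U$ and $U(\cdot,T)$. Put
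$$\mathcal R=[a_1,a_2]\times(0,T],\qquad Z=\mathcal R\cap\{U=\lambda\},\qquad\Xi=(-\partial_tU,\partial_xU).$$
The set $Z$ does not meet the vertical sides of $\mathcal R$. The field $\Xi$ is tangent to $\{U=\lambda\}$. By (3.1), $\Xi=-t^\alpha\nabla V$, so
$$\Xi\cdot\nabla V=-t^{-\alpha}|\nabla U|^2<0\quad\text{on }Z.\tag{5.2}$$

The set $Z$ meets the top side in finitely many points. Call such a point an *entrance* if $\partial_xU<0$ there, and an *exit* if $\partial_xU>0$. The field $\Xi$ points into $\mathcal R$ at entrances and out of $\mathcal R$ at exits. Since $U(a_1,T)>\lambda>U(a_2,T)$, there is exactly one more entrance than there are exits.

Follow the trajectory of $\Xi$ from an entrance. While it remains in $\mathcal R$, it lies in $Z$ and $V$ decreases along it. By (5.1), its height satisfies
$$t^\alpha\ge c_\lambda\Big/\max_{[a_1,a_2]}V(\cdot,T).$$
So it stays in a compact subset of $Z$, where by (5.2) $V$ decreases at a rate bounded away from zero. As $V\ge0$, the trajectory returns to the top side in finite time, and its first return is at an exit.

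By backward uniqueness for the flow, different entrances lead to different exits. This contradicts the count.

Thus every point of density $0$ lies to the left of every point of density $1$. The Lebesgue density theorem finishes the proof. ∎

### Proof of Theorem C

We may assume $x=0$ and $\nu_E^\alpha(0)=e_n$.

**Tangent sets.** We first recall the argument of [3, 6]. Let $\lambda_r=D^\alpha\chi_{E/r}$ and fix $R$. By scaling, $\lambda_r(B_R)/|\lambda_r|(B_R)\to e_n$ as $r\to0$. Testing with cutoffs of $B_R$ as in the proof of Theorem B gives $|\lambda_r(B_R)|\le C_R$. Hence $\limsup_{r\to0}|\lambda_r|(B_R)\le C_R$. By Cauchy–Schwarz,
$$\Big(\big|\lambda_r-e_n|\lambda_r|\big|(B_R)\Big)^2\le2|\lambda_r|(B_R)\,\big(|\lambda_r|(B_R)-e_n\cdot\lambda_r(B_R)\big)\longrightarrow0 .$$

By Lemma 2.2(2), every sequence $r_k\to0$ has a subsequence along which $E/r_k$ converges in $L^1_{\rm loc}$ to a set $F$. The last display gives $D_i^\alpha\chi_F=0$ for $i<n$ and $D_n^\alpha\chi_F\ge0$. By Lemma 2.2(3),(4) and Proposition 5.1,
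$$F=H_c:=\{y_n>c\}\quad\text{for some }c\in[-\infty,\infty].$$

**Uniqueness.** Put $\vartheta(r)=|E\cap B_r|/|B_r|$ and $d(r)=|\vartheta(r)-\frac12|$. Both are $n$-Lipschitz functions of $\log r$. Let $d_c$ be the function $d$ for the set $H_c$. If $0<d_c(1)<\frac12$, then $0<|c|<1$, and so
$$d_c(\tau)>d_c(1)\quad\text{for all }\tau\in(0,1).\tag{5.3}$$

Suppose that $\liminf_{r\to0}d<l_1<l_2<\limsup_{r\to0}d$. Take $s_k\to0$ with $d(s_k)<l_1$. Let $r_k$ be the smallest $r>s_k$ with $d(r)=l_2$. Then $r_k\to0$, $d\le l_2$ on $[s_k,r_k]$, and $s_k\le\tau r_k$ with $\tau=e^{-(l_2-l_1)/n}<1$. A subsequential limit $H_c$ of $E/r_k$ therefore has $d_c(\tau)\le l_2=d_c(1)$. This contradicts (5.3).

So $d(r)$ has a limit $l$ as $r\to0$, and every tangent set $H_c$ has $d_c\equiv l$. There are two cases.

- If $l=0$, then $c=0$ for every tangent set.
- Otherwise $l=\frac12$ and $c=\pm\infty$. Since $\vartheta$ is continuous, either $\vartheta\to0$ or $\vartheta\to1$.

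In both cases the tangent set is unique.

**Structure.** Del Nin [7, Thm. 1.2] proved that, for any $u\in L^1_{\rm loc}$, the points $x$ at which $u(x+r\,\cdot)$ converges in $L^1(B_1)$ to a nonconstant function are covered by countably many $(n-1)$-dimensional Lipschitz graphs. Apply this to $u=\chi_E$. The graphs are Lebesgue null, hence $|D^\alpha\chi_E|$-null by Theorem B(3). ∎

## 6. Realization with concentrating profiles

We work on $\mathbb R$ until the last paragraph of this section. Let
$$Y=\{g\in C_b(\mathbb R):D^\alpha g\in L^1\},\qquad\|g\|_Y=\|g\|_\infty+\|D^\alpha g\|_1 .$$
This is a Banach space containing $C_c^\infty$ and the constants. For an interval $J$, let $\mathcal E_p(g;J)$ be the integral $\mathcal E_p(g)$ restricted to $J\times J$.

Let $K(x)=\kappa\operatorname{sgn}(x)|x|^{\alpha-1}$, with $\kappa>0$ chosen so that convolution with $K$ has symbol $-i\operatorname{sgn}(\xi)|\xi|^{-\alpha}$. This inverts $\nabla^\alpha$. So for a compactly supported step function $m$ we have $K*m\in Y$ and $D^\alpha(K*m)=m$. With $I=[-\frac12,\frac12]$, put
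$$w(z)=K*\chi_I(z)=\frac\kappa\alpha\Big(|z+\tfrac12|^\alpha-|z-\tfrac12|^\alpha\Big),\qquad\omega=\|w\|_\infty .$$
The function $w$ is odd and continuous, and $|w(z)|\le C(1+|z|)^{\alpha-1}$.

As in [8], we add to a fractional gradient a mean-zero oscillation of period $\varepsilon$, with error $O(\varepsilon^\alpha)$. Here the cell profile concentrates as $\varepsilon\to0$, at the rate for which the potential keeps a fixed height.

**Lemma 6.1.** *Let $J$ be a compact interval and $h,\theta>0$. Split $J$ into $N$ cells $J_i$ of length $\varepsilon$, with midpoints $x_i$. Define $\delta$ by $\theta\delta^{1-\alpha}=h\varepsilon$, and put*
$$m_N=\theta\delta^{-\alpha}\sum_i\chi_{x_i+\delta I}.$$
*Then $\int m_N=h|J|$, and $\delta/\varepsilon\to0$ as $N\to\infty$. For large $N$, uniformly in $x$,*
$$K*(m_N-h\chi_J)(x)=\begin{cases}\theta\,w\big(\frac{x-x_i}\delta\big)+O(h\varepsilon^\alpha),&x\in J_i,\\[2pt]O(h\varepsilon^\alpha),&x\notin J.\end{cases}$$

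*Proof.* The first two assertions are immediate. Assume $\delta\le\varepsilon/2$. The function $\sigma_i=\theta\delta^{-\alpha}\chi_{x_i+\delta I}-h\chi_{J_i}$ is supported in $J_i$, has mean zero, and satisfies $\|\sigma_i\|_1\le2h\varepsilon$. Moreover
$$K*\sigma_i(x)=\theta\,w\Big(\frac{x-x_i}\delta\Big)-h\varepsilon^\alpha w\Big(\frac{x-x_i}\varepsilon\Big).$$
For $|x-x_i|\ge\varepsilon/2$ we have
$$|K*\sigma_i(x)|\le Ch\varepsilon^2|x-x_i|^{\alpha-2}.$$
When $|x-x_i|\le\varepsilon$ this follows from the formula and the decay of $w$. Otherwise it follows from the mean-zero property. Summing over $i$, with $\sum_kk^{\alpha-2}<\infty$, proves the lemma. ∎

We apply this lemma about $\theta^{-2}$ times. The mass of the fractional gradient never changes, and the potential performs a stopped random walk with steps of size about $\theta$.

**Proposition 6.2.** *Let $g\in Y$ and $\Phi\in C^\infty(\mathbb R)$, and suppose $\Phi''(g(x_0))\ne0$ for some $x_0\in(0,1)$. Let $1\le p<3$ and $\sigma,L>0$. Then there is $v\in Y$ with*
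$$\|v\|_Y\le4\sigma,\qquad\mathcal E_p(v;(0,1))\ge L,\qquad|D^\alpha\Phi(g+v)|((0,1))\ge L .$$

*Proof.* Decrease $\sigma$ if necessary, and choose a compact interval $J_0\subset(0,1)$ around $x_0$, of length $\ell\le\sigma$, such that

- $\|K*\chi_{J_0}\|_\infty=\omega\ell^\alpha\le\sigma/2$;
- $\Phi''$ does not vanish on the compact set $\Sigma=g(J_0)+[-3\sigma,3\sigma]$.

**A test function.** The Riesz potential $I_{1-\alpha}(w^2)=c\,|\cdot|^{-\alpha}*w^2$ is positive. It is continuous and tends to $0$ at infinity, because $w^2\le C(1+|z|)^{2\alpha-2}$ and $2-2\alpha>1-\alpha$. So it is not constant on $(1,\infty)$. Hence there is $\psi\in C_c^\infty((1,\infty))$ with $|\psi|\le1$ and
$$\int w^2\,\nabla^\alpha\psi=\int\psi'\,I_{1-\alpha}(w^2)\ne0 .$$
Also $\int\nabla^\alpha\psi=0$ and $\int w\nabla^\alpha\psi=-\int_I\psi=0$. By Taylor's formula there is $c_1>0$ such that, for all small $\theta$,
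$$\Big|\int\Phi(a+\theta w)\,\nabla^\alpha\psi\Big|\ge2c_1\theta^2\qquad(a\in\Sigma).\tag{6.1}$$
Fix also $c_2$ with $0<c_2<\mathcal E_p(w;I)$. Let $\theta<\sigma/\omega$ be small enough for (6.1), and put $j_*=\lfloor\sigma^2/(4\theta^2\omega^2)\rfloor$.

**The induction.** For $0\le j\le j_*$ we construct $m_j=\sum_Jh_J\chi_J$ with $\int m_j=\ell$. The sum is finite, $h_J>0$, and the $J$ are nonoverlapping compact intervals in $J_0$. With $v_j=K*m_j$ and $O_j=(0,1)\setminus\operatorname{supp}m_j$, we require:

- (a) $\|v_j\|_\infty<3\sigma$;
- (b) $\int v_j^2m_j\le\ell(\sigma^2/4+j\theta^2\omega^2)$;
- (c) $\mathcal E_p(v_j;(0,1))\ge jc_2\theta^{p-1}\ell/4$;
- (d) $|D^\alpha\Phi(g+v_j)|(O_j)\ge jc_1\theta\ell/4$.

Start with $m_0=\chi_{J_0}$. Given $m_j$ with $j<j_*$, subdivide its intervals so that $v_j$ oscillates by at most $\sigma$ on each. Call $J$ *active* if $\min_J|v_j|\le\sigma$. On active intervals $|v_j|\le2\sigma$. By (b), $\int v_j^2m_j\le\ell\sigma^2/2$. So by Chebyshev's inequality the active intervals carry $m_j$-mass $\ell_j\ge\ell/2$.

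On each active $J$, replace $h_J\chi_J$ as in Lemma 6.1, using $N$ cells. Call the result $m^N$, and put $v^N=K*m^N$ and $O^N=(0,1)\setminus\operatorname{supp}m^N\supset O_j$. Enumerate all the new intervals as $x_i+\delta_iI$. Conservation of mass gives
$$\sum_i\delta_i^{1-\alpha}=\ell_j/\theta .\tag{6.2}$$
By Lemma 6.1, $v^N\to v_j$ boundedly and in measure as $N\to\infty$. Moreover, for each fixed $R$,
$$v^N(x_i+\delta_iz)=v_j(x_i)+\theta w(z)+o(1)\quad\text{uniformly in }i\text{ and }|z|\le R.\tag{6.3}$$
We check that $m_{j+1}=m^N$ satisfies (a)–(d) when $N$ is large.

(a) On active intervals, $|v^N|\le2\sigma+\theta\omega+o(1)$. Elsewhere, $|v^N|\le\|v_j\|_\infty+o(1)$.

(b) By (6.3) and the oddness of $w$,
$$\int(v^N)^2m^N\longrightarrow\int v_j^2m_j+\theta^2\ell_j\int_Iw^2 .$$
This suffices because $\int_Iw^2<\omega^2$.

(c) Fix $\tau>0$. The contribution of the pairs with $|x-y|>\tau$ converges to the corresponding contribution for $v_j$. For large $N$ the squares $(x_i+\delta_iI)^2$ are disjoint and lie in $\{|x-y|\le\tau\}$. By (6.3) and Fatou's lemma, each contributes at least $c_2\theta^p\delta_i^{1-\alpha}$. Using (6.2) and letting $\tau\to0$,
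$$\liminf_N\mathcal E_p(v^N;(0,1))\ge\mathcal E_p(v_j;(0,1))+c_2\theta^{p-1}\ell/2 .$$

(d) Let $\psi_i=\pm\psi((\cdot-x_i)/\delta_i)$. For large $N$ these functions have disjoint supports, contained in $O^N\setminus O_j$. We use (6.1), (6.3), the continuity of $g$, and $\nabla^\alpha\psi\in L^1$. They show that, for large $N$ and a suitable choice of signs,
$$\int\Phi(g+v^N)\,\nabla^\alpha\psi_i\ge c_1\theta^2\delta_i^{1-\alpha}\quad\text{for all }i .$$
For any fixed $\varphi\in C_c^\infty(O_j)$ with $|\varphi|\le1$,
$$\int\Phi(g+v^N)\nabla^\alpha\varphi\longrightarrow\int\Phi(g+v_j)\nabla^\alpha\varphi .$$
Test with $\varphi+\sum_i\psi_i$, use (6.2), and take the supremum over $\varphi$. We obtain
$$\liminf_N|D^\alpha\Phi(g+v^N)|(O^N)\ge|D^\alpha\Phi(g+v_j)|(O_j)+c_1\theta\ell/2 .$$

This completes the induction. The function $v=v_{j_*}$ has $\|v\|_Y\le3\sigma+\ell\le4\sigma$. As $\theta\to0$, the lower bounds in (c) and (d) grow like $\theta^{p-3}$ and $\theta^{-1}$. Both exceed $L$ for small $\theta$. ∎

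### Proof of Theorem D

**A profile for (1).** For $1\le p<3$ and $L<\infty$, the set $\{g\in Y:\mathcal E_p(g;(0,1))\le L\}$ is closed. It has empty interior, because $\mathcal E_p^{1/p}$ satisfies the triangle inequality and, by Proposition 6.2 with $\Phi(s)=s^2$, is unbounded on every ball about $0$.

By Baire's theorem, some $g\in Y$ has $\mathcal E_{p_k}(g;(0,1))=\infty$ along a sequence $p_k\uparrow3$. Since $g$ is bounded, $\mathcal E_p(g;(0,1))=\infty$ for all $1\le p<3$.

**A profile for (2).** Suppose that $|D^\alpha\Phi(g)|((0,1))<\infty$ for every $g\in Y$. We show that $\Phi$ is affine.

This functional of $g$ is lower semicontinuous on $Y$. Fix $R>0$. Apply Baire's theorem in the nonempty open set of those $g\in Y$ with $\inf_{(0,1)}g<-R$ and $\sup_{(0,1)}g>R$. We find such a $g$, and $\tau,L>0$, with
$$|D^\alpha\Phi(g+v)|((0,1))\le L\quad\text{whenever }\|v\|_Y\le2\tau .$$
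Let $\Phi_\varepsilon$ be a mollification of $\Phi$ at scale $\varepsilon<\tau$. Then $\Phi_\varepsilon(g+v)$ is an average of the functions $\Phi(g+v-a)$ over constants $|a|\le\varepsilon$. Hence
$$|D^\alpha\Phi_\varepsilon(g+v)|((0,1))\le L\quad\text{whenever }\|v\|_Y\le\tau .$$
Proposition 6.2 forces $\Phi_\varepsilon''=0$ on $g((0,1))$, which contains $[-R,R]$. Letting $\varepsilon\to0$, we see that $\Phi$ is affine on $[-R,R]$. As $R$ is arbitrary, $\Phi$ is affine.

So for non-affine $\Phi$ there is $g\in Y$ with $|D^\alpha\Phi(g)|((0,1))=\infty$.

**Passage to $\mathbb R^n$.** For either profile $g$, put $G(x)=g(x_n)$ and $f=\eta G$, where $\eta\in C_c^\infty(\mathbb R^n)$ equals $1$ near $[0,1]^n$. By Lemmas 2.1 and 2.2(4), $f\in X$.

In case (1), integrating out $x'$ and $y'$ over $(0,1)^{n-1}$ gives $\mathcal E_p(f)\ge c\,\mathcal E_p(g;(0,1))=\infty$.

In case (2), Lemma 2.2(4) gives $|D^\alpha\Phi(G)|((0,1)^n)=\infty$. The function $\Phi(f)-\Phi(G)$ is bounded and vanishes near $[0,1]^n$, so its fractional gradient is bounded on that cube. Hence $|D^\alpha\Phi(f)|((0,1)^n)=\infty$. ∎
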